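\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\one}{{}^\frown}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Rbar}{\bar{\mathbb{R}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}
\newtheorem{convention}[theo]{Convention}

\title[Weak square can fail everywhere]{The failure of weak square at every uncountable cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E35. Secondary: 03E05, 03E55.}

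\begin{document}

\begin{abstract}
Let $\Omega$ be an inaccessible cardinal which is a stationary limit of supercompact cardinals. We construct a generic extension with an inaccessible cardinal $\theta$ such that, in $V_\theta$, the weak square principle $\square^*_\mu$ fails for every uncountable cardinal $\mu$. Equivalently, $\aleph_1$ is the only successor cardinal which carries a special Aronszajn tree. This settles the version for special trees on successor cardinals of the problem of Foreman and Magidor on the tree property.
\end{abstract}
\maketitle

\section{Introduction}

Special Aronszajn trees are the most robust counterexamples to the tree property. Recall that a $\mu^+$-tree is \emph{special} if it admits a map into $\mu$ which is injective on chains. By a theorem of Jensen \cite{Jen}, such a tree exists if and only if $\square^*_\mu$ holds. This principle asserts that there are non-empty families $\mathcal C_\beta$, for limit $\beta<\mu^+$, each consisting of at most $\mu$ clubs in $\beta$ of order type ${\leq}\mu$, such that $C\cap\alpha\in\mathcal C_\alpha$ whenever $\alpha$ is a limit point of some $C\in\mathcal C_\beta$. For singular $\mu$ the order types may be taken to be ${<}\mu$ (see \cite{CFM}). Special $\aleph_1$-trees exist in ZFC, and Specker showed that there is a special $\mu^+$-tree whenever $\mu^{<\mu}=\mu$. In 1972, Mitchell \cite{Mit} used a Mahlo cardinal to obtain a model without special $\aleph_2$-trees.

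In the 1980s Foreman and Magidor asked whether all regular cardinals above $\aleph_1$ can have the tree property. A positive answer requires a positive answer to the following question, which motivates \cite{Ung21} and \cite{BLU} and is listed among the obstacles in \cite{Long}: \emph{is it consistent that $\square^*_\mu$ fails for all uncountable $\mu$?} By Specker's theorem the GCH has to fail everywhere in such a model, as it does in that of Foreman and Woodin \cite{FW}. In particular, $\mathsf{SCH}_\kappa$ and $\square^*_\kappa$ must both fail at each singular strong limit $\kappa$. The difficulty is that the usual way to refute $\square^*_\kappa$ is to have a supercompact cardinal below $\kappa$, and this implies $\mathsf{SCH}_\kappa$.

At a single $\kappa$ the difficulty was overcome by Gitik and Sharon \cite{GS}. Later, Neeman \cite{Nee} added the tree property at $\kappa^+$, Sinapova \cite{Sin} added it at $\kappa^{++}$, and Poveda \cite{Pov} did so for any cofinality and with $2^\kappa$ arbitrarily large. As for many cardinals at once, Unger \cite{Ung21} eliminated special trees on the successor cardinals of $[\aleph_2,\aleph_{\omega^2+3}]$ with $\aleph_{\omega^2}$ strong limit, and Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{Long} obtained the tree property on that interval. Ben-Neria, Lambie-Hanson and Unger \cite{BLU} and Gitik \cite{Git21} made SCH and weak square fail together at class many singular cardinals, in Gitik's case on a club. Jakob and Poveda \cite{JP} made approachability, hence weak square, fail at all singular cardinals.

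In this paper we answer the above question in the affirmative.

\begin{theo}[Main Theorem]\label{main}
Assume that there is an inaccessible cardinal which is a stationary limit of supercompact cardinals (an extendible cardinal suffices). Then there is a generic extension with an inaccessible cardinal $\theta$ such that the following hold in $V_\theta$:
\begin{enumerate}
\item $\square^*_\mu$ fails for every uncountable cardinal $\mu$. That is, no successor cardinal above $\aleph_1$ carries a special Aronszajn tree.
\item $2^\mu>\mu^+$ for every infinite cardinal $\mu$.
\end{enumerate}
\end{theo}

Our starting point is the device by which Poveda \cite{Pov}, following \cite{Ung13}, \cite{FHS} and \cite{GP}, turns a large cardinal into $\kappa^{++}$ while making $2^\kappa$ larger. The collapsing component of Mitchell forcing is made shorter than the Prikry-type component, and each of its coordinates consults only a small piece of the latter. We recast this as a poset of terms which can be attached to any long sequence of new sets, and we use it for all our collapses.

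The Prikry-type component is a version of Gitik's forcing with overlapping extenders \cite{Git19}, presented with objects in the style of Merimovich \cite{Mer}. Versions with interleaved collapses and with supercompact extenders are due to Jirattikansakul \cite{Jir1,Jir2}, and the use of a reduced product to analyse such a forcing comes from \cite{BHU}. Two further ingredients make a global result possible. The first is a proof of the Prikry property which puts no bound on the number of extenders. The second concerns the constraints for the interleaved collapses. These add unwanted collapses above each singular strong limit, and we make them harmless by collapsing along sparser and sparser classes of supercompact cardinals.

In Section \ref{overview} we fix the large cardinals and the collapses. Section \ref{extenders} is devoted to the Prikry-type forcing, and Section \ref{construction} to the main forcing $\bb R$. We deal with successors of regular cardinals in Section \ref{regular} and with successors of singular cardinals in Section \ref{singular}. We make no claim about non-special trees.

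\section{An overview on Mitchell collapses}\label{overview}

\begin{convention}
A poset is $\tau$-closed if decreasing sequences of length ${<}\tau$ have lower bounds. Projections are only required to have dense range. Products have full support unless stated otherwise. We freely use Easton's lemma: if $\bb A$ is $\tau$-cc and $\bb B$ is $\tau$-closed, then $\bb A$ is $\tau$-cc in $V^{\bb B}$, and $\bb B$ adds no ${<}\tau$-sequences of ordinals to $V^{\bb A}$. We also use that an intermediate model of ZFC cuts a $\tau$-cc extension into two $\tau$-cc extensions.
\end{convention}

\begin{fact}[Unger {\cite[Lemma 6]{Ung12}}; see also {\cite[\S2.3]{Long}}]\label{unger}
Let $\tau<\gamma\leq 2^{<\tau}$, with $\tau$ and $\gamma$ regular and uncountable. Let $\bb B$ be $\tau$-closed and let $V'$ be a $\tau$-cc extension of $V$. Then forcing with $\bb B$ over $V'$ adds no cofinal branch to a $\gamma$-tree of $V'$.
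\end{fact}

\subsection{The ground model}
Let $\Omega$ be an inaccessible stationary limit of supercompact cardinals. There is an Easton support iteration of length $\Omega$ after which each supercompact $\rho<\Omega$ is indestructible under $\rho$-directed closed forcing (\cite{Apt}; see also \cite[\S2.2]{Long}). It is $\Omega$-cc, as $\Omega$ is Mahlo. So we may assume that there is a stationary set $K\subseteq\Omega$ of indestructibly supercompact cardinals.

For $\xi<\Omega$, let $K_\xi$ be the set of those $\rho\in K$ which are limit points of $K_\zeta$ for all $\zeta<\xi$. By induction, each $K_\xi$ is stationary. Taking a diagonal intersection, fix $\Lambda\in K_\Lambda$. Put $\bar\Lambda:=\Omega$ and $K^\Lambda:=K$.

\begin{lemma}\label{system}
There are an inaccessible $\theta<\Lambda$, an unbounded $S\subseteq\theta$, cardinals $\bar a$ and sets $K^a\subseteq\bar a$ for $a\in S$, and maps $j_{ab}$ for $a<b$ in $S^+:=S\cup\{\Lambda\}$, such that:
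\begin{enumerate}
\item $\sup\{\bar b\mid b\in S\cap a\}<a<\bar a$ for $a\in S$, and all limit points of $S$ below $\theta$ are singular.
\item $j_{ab}\colon V_{\bar a+1}\to V_{\bar b+1}$ is elementary with critical point $a$, $j_{ab}(a)=b$ and $j_{ab}(K^a)=K^b$.
\item $j_{bc}\circ j_{ab}=j_{ac}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $X\subseteq V_\Omega$ there are $a<\bar a<\Lambda$ and an elementary map $k\colon V_{\bar a+1}\to V_{\Omega+1}$ with critical point $a$, $k(a)=\Lambda$ and $X\in\operatorname{ran}(k)$. To see this, reflect the restriction to $V_{\Omega+1}$ of a $|V_{\Omega+1}|$-supercompactness embedding for $\Lambda$, as in \cite{Mag}. Recursively choose such maps $k_i$, for $i<\Lambda$, so that $\operatorname{ran}(k_i)$ contains $K$ and a code for $\langle k_{i'}\mid i'<i\rangle$. Since $\operatorname{ran}(k_i)\cap V_\Lambda=V_{a_i}$, we get $\sup_{i'<i}\bar a_{i'}<a_i$, and hence $\operatorname{ran}(k_{i'})\subseteq\operatorname{ran}(k_i)$ for $i'<i$.

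As $\Lambda$ is Mahlo, the $a_i$ have a least regular limit point $\theta<\Lambda$. Let $S$ consist of those below $\theta$. Put $K^{a_i}:=k_i^{-1}(K)$, $j_{a_i\Lambda}:=k_i$ and $j_{a_{i'}a_i}:=k_i^{-1}\circ k_{i'}$.
\end{proof}

Let $K^a_\xi$ be computed from $K^a$ as $K_\xi$ was from $K$. By elementarity, if $\xi<a\leq b$ with $a,b\in S^+$, then $K^b_\xi\cap a=K_\xi\cap a$, and this set is unbounded in $a$. Moreover $a\in K^a$, and each element of $K^a\cup\{\bar a\}$ is an inaccessible with stationarily many Mahlo cardinals below it.

\subsection{Collapsing terms}
Let $\pi$ be regular and uncountable. A \emph{formula} is an infinitary propositional formula of size ${<}\pi$ in variables $v_{\xi,i}$, where $\xi$ is an ordinal and $i<\pi$. It is \emph{below $\alpha$} if only indices $\xi<\alpha$ occur. An \emph{assignment} is a sequence $t=\langle t_\xi\rangle$ of subsets of $\pi$, in any generic extension. It makes $v_{\xi,i}$ true iff $i\in t_\xi$. By $\Sigma^1_1$-absoluteness, the truth of a formula under all assignments can be tested in any extension where the formula is countable, so this notion is absolute.

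An \emph{$\alpha$-term} is a set $w$ of fewer than $\pi$ triples $(\varphi,i,\beta)$, with $\varphi$ below $\alpha$, $i<\pi$ and $\beta<\alpha$, such that
$$w^t:=\{(i,\beta)\mid (\varphi,i,\beta)\in w\text{ for some $\varphi$ true under }t\}$$
is a function for every assignment $t$. Terms can be \emph{glued}. Given fewer than $\pi$ many $\alpha$-terms $w_n$ and formulas $\varphi_n$ below $\alpha$, there is an $\alpha$-term whose value is $\bigcup\{w_n^t\mid t\models\varphi_n\}$ whenever this union is a function, and $\emptyset$ otherwise. This is because being a function, like $w_0^t\subseteq w_1^t$, is expressed by a formula below $\alpha$.

\begin{defi}
For $\rho>\pi$ inaccessible, $\bb U(\pi,\rho)$ consists of the functions $z$ with $\dom(z)\in[\rho\setminus\pi]^{<\pi}$ such that each $z(\alpha)$ is an $\alpha$-term. Write $z'\leq^t z$ if $\dom(z')\supseteq\dom(z)$ and $z'(\alpha)^t\supseteq z(\alpha)^t$ for all $\alpha\in\dom(z)$. The order of $\bb U(\pi,\rho)$ is given by $z'\leq z$ iff $z'\leq^t z$ for all assignments $t$.
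\end{defi}

By gluing, $\bb U(\pi,\rho)$ is $\pi$-directed closed. For each $t$, the identity is a projection from it onto $(\bb U(\pi,\rho),\leq^t)$. Indeed, if $z'\leq^t z$, let $z''(\alpha)$ take the value of $z'(\alpha)$ when this extends the value of $z(\alpha)$, and the value of $z(\alpha)$ otherwise. Then $z''\leq z$ and $z''\leq^t z'$. This argument applies coordinatewise to products. By density, both orders collapse every ordinal in $(\pi,\rho)$ to have size ${\leq}\pi$.

\begin{defi}
A poset \emph{splits} at a regular cardinal $\gamma$ if it is the product of a $\gamma$-cc poset (the \emph{low part}) and a $\gamma$-closed poset (the \emph{high part}).
\end{defi}

Such a poset preserves the stationary subsets of $\gamma$, and it keeps cofinalities ${\geq}\gamma$ from dropping below $\gamma$. Hence a poset which splits at cofinally many $\gamma$ below a singular cardinal $\sigma$ preserves $\sigma$ and $\sigma^+$.

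By an \emph{Easton product} we mean a product of posets $\bb U(\pi,\rho)$, over pairwise disjoint intervals $(\pi,\rho)$, in which the set of $\rho$'s in the support of a condition is bounded below every inaccessible.

\begin{lemma}\label{split}
Let $\gamma$ be Mahlo. A product of fewer than $\gamma$ posets of the following kinds is $\gamma$-Knaster:
\begin{enumerate}
\item[(a)] posets of size ${<}\gamma$;
\item[(b)] the partial functions of size ${<}\tau$ from a set to an ordinal ${<}\gamma$, where $\tau<\gamma$;
\item[(c)] Easton products in which all $\rho$'s are ${\leq}\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\langle p_\alpha\mid\alpha<\gamma\rangle$ be conditions. For all large inaccessible $\alpha$, the restriction to $\alpha$ of the (c)-components of $p_\alpha$ lies in $V_\alpha$. By Fodor's lemma we may assume that these restrictions, and the (a)-components, are constant. Thinning out, the rest of the (c)-components have disjoint domains. The $\Delta$-system lemma takes care of (b).
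\end{proof}

If $\gamma$ lies in none of the open intervals of an Easton product, then that product factors into a poset of kind (c) and a $\gamma$-directed closed one. All our claims that a poset splits at a Mahlo cardinal follow from this remark, Lemma \ref{split}, and the fact that a $\gamma$-Knaster poset times a $\gamma$-cc poset is $\gamma$-cc.

\subsection{The intervals}
Let $\bar S$ consist of $\omega$, the elements of $S$, and the limit points of $S$ below $\theta$. We call the latter \emph{limit} elements and reserve the letter $\kappa$ for them. For $e\in\bar S$ put $e^*:=\min(S\setminus(e+1))$. Each $c\in S$ equals $e^*$ for a unique $e\in\bar S$, which we denote by $\hat c$. For $\lambda\in S^+$ above $e$, put $\pi^\lambda_e:=\min(K^\lambda_e\setminus(\lambda+1))$. Define
$$(\pi_e,\eta_e):=\begin{cases}
(\omega,\ \omega_1), & \text{if } e=\omega;\\
(\pi^e_{\hat e},\ \bar e), & \text{if } e\in S;\\
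(e^+,\ \min(K_e\setminus(e+1))), & \text{if $e$ is limit.}
\end{cases}$$
Thus $e\leq\pi_e<\eta_e<e^*$.

Let $F^\lambda_e$ be the closure of $\{\eta_e\}\cup(K^\lambda_e\cap(\eta_e,\pi^\lambda_e])$. For consecutive elements $\sigma<\rho$ of $F^\lambda_e$, form the interval $(\sigma,\rho)$ if $\sigma$ is regular, and $(\sigma^+,\rho)$ if $\sigma$ is singular. Let $\mathcal I^\lambda_e$ be the set of these intervals. None of them contains a limit point of $K^\lambda_e$. In particular, none of them meets $S\cap(e,\lambda]$, or $K^\lambda_{e'}$ for $e'>e$.

\begin{notation}
Let $e\in\bar S$ and let $\lambda\in S^+$ be above $e$.
\begin{itemize}
\item $\bb E^\lambda_e$ is the Easton product of the $\bb U(\pi,\rho)$ for $(\pi,\rho)\in\mathcal I^\lambda_e$.
\item $\bb A^\lambda_e:=\Add(\pi_e,\bar\lambda)$. Its generic sequence $\dot t$ of subsets of $\pi_e$ is an assignment for every factor of $\bb E^\lambda_e$.
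\item $\bb M^\lambda_e$ is the set $\bb A^\lambda_e\times\bb E^\lambda_e$, where $(q',z')\leq(q,z)$ iff $q'\leq q$ and $q'$ forces that $z'\leq^{\dot t}z$ in every factor.
\item $\bb F^\lambda_e$ is the poset of partial functions from $\lambda$ to $e$ of size ${<}\pi_e$ if $e\in S$, and is trivial otherwise.
\item $\bb U_e:=\bb U(\pi_e,\eta_e)$ if $e\neq\omega$, and $\bb U_\omega$ is trivial. We write $\bb U_{<\alpha}$ for $\prod_{e\in\bar S\cap\alpha}\bb U_e$.
\end{itemize}
\end{notation}

The Mitchell forcing $\bb M^\lambda_e$ is a projection of $\bb A^\lambda_e\times\bb E^\lambda_e$, and by gluing it is $\pi_e$-closed. Also, $|\bb U_{<c}|<c$ for $c\in S$. The \emph{target intervals} of $e$ are the members of $\mathcal I^{e^*}_e$ and, if $e\neq\omega$, the interval $(\pi_e,\eta_e)$. These are the intervals that will be collapsed in the final model.

\section{Overlapping extenders of arbitrary length}\label{extenders}

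\subsection{The conditions}
Let $\bb P_\omega$ be trivial. By recursion on $b\in S^+$ we define posets $\bb P^\lambda_b\subseteq V_{\bar\lambda}$ for all $\lambda\in S^+\setminus b$. We write $\bb P_b:=\bb P^b_b$ and
$$\mathfrak A^\lambda_b:=(V_{\bar\lambda},\in,\lambda,\bb P^\lambda_b,\leq).$$
The definition of $\bb P^\lambda_b$ will take place in $V_{\bar\lambda+1}$, by a formula independent of $\lambda$. Its parameters are $\lambda$, $K^\lambda$, some elements of $V_b$, and
$$J^\lambda:=\{(a,Y,x)\mid a\in S\cap b,\ Y\in V_{\bar a+1},\ x\in j_{a\lambda}(Y)\}.$$
Lemma \ref{system}(3) gives $j_{b\lambda}(J^b)=J^\lambda$, an therefore $j_{b\lambda}(\mathfrak A^b_b)=\mathfrak A^\lambda_b$.

\begin{defi}
Let $c\in S\cap\lambda$ and put $B:=V_{\eta_{\hat c}+1}$. A \emph{$c$-model} is an $N\prec\mathfrak A^\lambda_c$ of size ${<}\pi_c$ with $B\cup\{B\}\subseteq N$. An \emph{object} on $N$ is an elementary map $\nu\colon X\to\mathfrak A^c_c$ such that $X\prec N$, $|X|<c$, $B\cup\{B\}\subseteq X$, and $\nu$ is the ident on $B$.
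\end{defi}

Note that if $Y\in\dom(\nu)$ and $|Y|\leq\eta_{\hat c}$, then $Y\subseteq\dom(\nu)$ and $\nu(Y)=\nu[Y]$. Also, $\nu$ maps ordinals below $\lambda$ to ordinals below $c$.

Let $\iota\colon V\to M$ be the ultrapower by the extender derived from $j_{c\lambda}$, with seeds in $V_{\bar\lambda}$. It extends $j_{c\lambda}$, and $V_{\bar\lambda}\subseteq M$. If $N$ is a $c$-model and $g\colon\xi\to N$ is a bijection, then $\iota\res N=\iota(g)\circ(j_{c\lambda}\res\xi)\circ g^{-1}\in M$. Since $|N|<\lambda=\iota(c)$, the map $m_N:=(\iota\res N)^{-1}$ is an object on $\iota(N)$ in the sense of $M$. Define an ultrafilter on the objects on $N$ by
$$A\in\mathcal U(N)\iff m_N\in\iota(A).$$
Equivalently, $g\circ(j_{c\lambda}\res\xi)^{-1}\in j_{c\lambda}(\{y\in V_{\bar c}\mid y\circ g^{-1}\in A\})$, so $\mathcal U(N)$ is definable as promised. The following properties are immediate.
\begin{itemize}
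\item[($\alpha$)] $\mathcal U(N)$ is $c$-complete, and each $x\in N$ is in the domain of almost every $\nu$.
\item[($\beta$)] If $N\subseteq N'$, then $\nu\mapsto\nu\res N$ projects $\mathcal U(N')$ to $\mathcal U(N)$.
\item[($\gamma$)] Let $F$ map a set in $\mathcal U(N)$ into $V_{\bar c}$, and put $x:=\iota(F)(m_N)\in V_{\bar\lambda}$. If $N\cup\{x\}\subseteq N'$, then $\nu(x)=F(\nu\res N)$ for $\mathcal U(N')$-almost all $\nu$.
\end{itemize}

\begin{defi}
A condition $p\in\bb P^\lambda_b$ has a \emph{height} $a=\hgt(p)\in(\{\omega\}\cup S)\cap b$ and consists of:
\begin{enumerate}
\item a \emph{stem} $s\in\bb P_a$;
\item $x_e\in\bb M^\lambda_e$ and $f_e\in\bb F^\lambda_e$, for each $e\in\bar S\cap[a,b)$;
\item a $c$-model $N_c$ and a set $A_c\in\mathcal U(N_c)$, for each $c\in S\cap(a,b)$.
\end{enumerate}
Let $p\res c\in\bb P^\lambda_c$ consist of the stem and the components with index ${<}c$. In (3) we require that $\dom(f_c)=N_c\cap\lambda$, and that $p\res c\in\dom(\nu)$ for all $\nu\in A_c$.
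\end{defi}

For a function $g$, let $f_c\oplus g$ be $f_c$ with its values on $\dom(g)\cap\lambda$ replaced by those of $g$. For $\nu\in A_c$, the \emph{one-step extension} $p\one\nu$ has height $c$, stem $\nu(p\res c)\in\bb P_c$, function $f_c\oplus\nu$, the same $x_c$, and the same components above $c$. It is a condition. Indeed, if $d>c$ and $\nu'\in A_d$, then $A_c\in\dom(\nu')$ and $|A_c|\leq\bar c\leq\eta_{\hat d}$. So $\nu\in\dom(\nu')$, and $(p\one\nu)\res d$ is definable from $\nu$ and $p\res d$.

\begin{defi}
Write $q\leq^*p$ if $\hgt(q)=\hgt(p)$, $s^q\leq s^p$, and for all relevant indices $x^q_e\leq x^p_e$, $f^q_e\supseteq f^p_e$, $N^q_c\supseteq N^p_c$ and $\{\nu\res N^p_c\mid\nu\in A^q_c\}\subseteq A^p_c$. Write $q\leq p$ if $q\leq^*p$ or $q\leq^*p\one\nu$ for some $\nu\in A^p_{\hgt(q)}$.
\end{defi}

Observe that $\leq^*$ allows the stem to be strengthened arbitrarily. If $q\leq p$ and $\hgt(q)<c$, then $q\res c\leq p\res c$. For $\nu\in A^q_c$, elementarity then gives $\nu(q\res c)\leq\nu(p\res c)$, whence $q\one\nu\leq^*p\one(\nu\res N^p_c)$. It follows that $\leq$ is transitive. This completes the recursion.

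\begin{lemma}[Completion]\label{completion}
Let $c\leq b\leq\lambda$ be in $S^+$ and let $q\in\bb P^\lambda_c$. Suppose that $x_e$ and $f_e$ are given for $e\in\bar S\cap[c,b)$. Suppose also that, for each $d\in S\cap[c,b)$, we are given fewer than $d$ pairs $(N,A)$ with $N$ a $d$-model and $A\in\mathcal U(N)$. Then there is $p\in\bb P^\lambda_b$ with $p\res c=q$, $x^p_e=x_e$ and $f^p_e\supseteq f_e$, such that $N\subseteq N^p_d$ and $\nu\res N\in A$ for all $\nu\in A^p_d$ and all pairs given at $d$.
\end{lemma}
\begin{proof}
By recursion on $d$, choose $N^p_d$ to contain $p\res d$ and to include $\dom(f_d)$ and the given models. Extend $f_d$ arbitrarily, and get $A^p_d$ from ($\alpha$) and ($\beta$).
\end{proof}

In particular, two conditions with the same height and stem, and with compatible $x_e$'s and $f_e$'s, are compatible.

\begin{prop}\label{factor}
Let $b\in S$ and $e=\hat b$. If $e$ is not limit, the conditions of height $e$ form a dense subset of $\bb P_b$ isomorphic to $\bb P_e\times\bb F^b_e\times\bb M^b_e$. If $e$ is limit, then $\bb P_b=\bb P^-_b\times\bb M^b_e$, where $\bb P^-_b$ is obtained by omitting $x_e$. In both cases $\bb P_b$ is $\pi_b$-cc and has size $\bar b$.
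\end{prop}
\begin{proof}
Only the chain condition needs comment. There are fewer than $b$ stems, and $\prod_{e'<b}(\bb F^b_{e'}\times\bb A^b_{e'}\times\bb E^b_{e'})$ is $\pi_b$-Knaster by Lemma \ref{split}. Now apply Lemma \ref{completion}.
\end{proof}

\subsection{Induced generics}
Write a condition of height $c$ as $(s,y)$, where $s$ is the stem. Then $(s',y)$ is a condition for every $s'\in\bb P_c$, since higher objects have $\bb P_c$ included in their domains. Let $\hgt(p)\leq c$ and let $O\subseteq\bb P_c$ be dense. Define $p[c,O]$ to be the set of all $(s,y)$ with $s\in O$ and $s\leq s_0$, where $(s_0,y)$ is $p$ if $\hgt(p)=c$, and ranges over the $p\one\nu$ for $\nu\in A_c$ otherwise.

\begin{lemma}\label{predense}
The following hold in $\bb P_\lambda$, for each $\lambda\in S^+$.
\begin{enumerate}
\item $p[c,O]$ is predense below $p$.
\item If $p$ and $p'$ are compatible and have height $c$, then their stems are compatible and $f^p_c\cup f^{p'}_c$ is a function.
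\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $\lambda$.

(1) Let $q\leq p$. We may assume that $d:=\hgt(q)\geq c$, and the case $d=c$ is clear. Otherwise $q\leq^*p\one\nu$ for some $\nu\in A_d$. The set $(p\res d)[c,O]$ lies in $\dom(\nu)$ and has size ${\leq}\bar c$. So $\nu$ maps it onto $\nu(p\res d)[c,O]$, which by induction is predense below $\nu(p\res d)$ in $\bb P_d$. Hence $s^q$ is compatible with $\nu(p'\res d)$ for some $p'\in p[c,O]$. Strengthening the stem of $q$ gives a common extension of $q$ and $p'\one\nu$.

(2) This is clear if there is a common extension of height $c$. Otherwise there is $q\leq^*p\one\nu,\,p'\one\nu'$ of height $d>c$. Both $\nu\res\lambda$ and $\nu'\res\lambda$ are included in $f^q_d$, so they agree on their common domain. The conditions $\nu(p\res d)$ and $\nu'(p'\res d)$ are compatible in $\bb P_d$, have height $c$, and have stems $s^p$ and $s^{p'}$. If $\xi\in\dom(f^p_c)\cap\dom(f^{p'}_c)$, their $c$-th functions take the values $f^p_c(\xi)$ and $f^{p'}_c(\xi)$ at $\nu(\xi)=\nu'(\xi)$. Now apply the induction hypothesis.
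\end{proof}

Let $G\subseteq\bb P_\lambda$ be generic, put $G_\lambda:=G$, and let $a$ be the least height occurring in $G$. For $c\in S\cap[a,\lambda)$, Lemma \ref{predense} shows that the stems of the conditions of height $c$ in $G$ generate a $\bb P_c$-generic filter $G_c$. For $c\in S\cap a$, define recursively $G_c:=(G_a)_c$. Since $\nu(p\res d)$ has the same height and stem as $p$, we have $(G_d)_c=G_c$ whenever $c<d$. Moreover:
\begin{equation}\tag{$\dagger$}
\text{if $(s_0,y)\in G$ has height $c$, $s\in G_c$ and $s\leq s_0$, then $(s,y)\in G$.}
\end{equation}
For this, apply Lemma \ref{predense}(1) to the dense set of stems which are below $s$ or incompatible with it.

Each $e\in\bar S\cap\lambda$ other than $\omega$ now receives an assignment $t^e$ for $\bb U_e$, consisting of $\eta_e$ distinct subsets of a cardinal below $\pi_e$.
\begin{itemize}
\item If $e\in S$, let $t^e$ be the $\bb A^e_{\hat e}$-generic sequence which $G_e$ provides by Proposition \ref{factor}.
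\item If $e=\kappa$ is limit and $\xi<\eta_\kappa$, let $t^\kappa_\xi\subseteq\kappa$ code the set of pairs $(c,f^p_c(\xi))$, where $p\in G_{\kappa^*}$ has height $c$ and $\xi\in\dom(f^p_c)$. By Lemma \ref{predense}(2) this set is a function. Objects are injective, so by density distinct ordinals $\xi$ give distinct functions. Note that $t^\kappa$ depends only on the $\bb P^-_{\kappa^*}$-generic.
\end{itemize}

\subsection{The Prikry property}
For $\lambda\in S^+$ put $\Rbar_\lambda:=\bb P_\lambda\times\bb U_{<\lambda}$. The height of $(p,u)$ is that of $p$. A condition of height $c\in S$ will be written as $(h,y)$, where the \emph{head} is $h=(s^p,u\res c)\in\Rbar_c$ and the \emph{tail} $y$ is everything else.

The poset $\Rbar_c$ of heads is $\pi_c$-cc. By Lemma \ref{completion}, the tails of height $c$ are $\pi_c$-closed, and we can always take a lower bound whose $c$-th function is the union of the given ones.

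\begin{defi}
A dense open set $\mathcal O\subseteq\Rbar_\lambda$ is \emph{amalgamable} if the following holds: whenever $c>\hgt(p)$ and $(p\one\nu,u)\in\mathcal O$ for all $\nu\in A^p_c$, the condition $(p,u)$ has an extension in $\mathcal O$ of the same height.
\end{defi}

We need two examples, both consequences of Lemma \ref{predense}(1). The set of conditions deciding a given sentence is amalgamable, by shrinking $A_c$. So is the set of conditions forcing a bound below $\theta$ for a given name for an ordinal below $\theta$, because $|A_c|<\theta$.

\begin{theo}[Prikry property]\label{prikry}
If $\mathcal O$ is amalgamable, then every $r\in\Rbar_\lambda$ has an extension in $\mathcal O$ of the same height.
\end{theo}
\begin{proof}
Suppose that $r$ has height $a$ and has no such extension. For $c\in S\cap(a,\lambda)$ we build a decreasing sequence of conditions $r_c\leq r$ of height $a$. We ensure that $r_c$ has no extension in $\mathcal O$ of height ${\leq}c$, and that all later conditions agree with $r_c$ at coordinates ${\leq}c$.

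At the start of each stage, and at the end, there is a lower bound which keeps the frozen coordinates. Indeed, an unfrozen $d\in S$ has been strengthened fewer than $d$ times, and a limit coordinate $\kappa$ has been strengthened at most $\kappa$ times and is $\kappa^+$-closed. So Lemma \ref{completion} applies. The final lower bound has no extension in $\mathcal O$, which is absurd.

It remains to describe stage $c$. Let $(p,u)$ be the current lower bound. It has no extension in $\mathcal O$ of height ${<}c$. Its components with index ${\geq}c$, without $N_c$ and $A_c$, form a tail $y_0$ of height $c$. A \emph{pattern} for a tail $y$ is a partial function $g$ from $\dom(f^y_c)$ to $c$ of size ${<}c$. As $\pi_c$ is inaccessible, there are fewer than $\pi_c$ patterns for $y$. So they all lie in the domains of the higher objects, and replacing $f^y_c$ by $f^y_c\oplus g$ gives a tail $y\oplus g$.

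\begin{claim}\label{fusion}
There are $y\leq y_0$ and a $c$-model $N\supseteq N^p_c$ with $\dom(f^y_c)=N\cap\lambda$ such that every pattern $g$ for $y$ has the following property: if $y'\leq y\oplus g$ and $(h,y')\in\mathcal O$, then $(h',y\oplus g)\in\mathcal O$ for some $h'\leq h$.
\end{claim}
\begin{proof}[Proof of claim]
First consider a single pattern $g$ for the current tail $y$. Suppose there is $(h,y')\in\mathcal O$ with $y'\leq y\oplus g$ and with $h$ incompatible with all heads chosen so far. Then choose $h$, and replace $y$ by $y'\oplus(f^y_c\res\dom(g))$. Take lower bounds at limits. Since $\Rbar_c$ is $\pi_c$-cc, this process halts before $\pi_c$ steps. At that point $g$ has the required property, and it keeps it when $y$ is strengthened.

In one round we can thus treat all patterns for a given tail. Perform $c$ rounds. Between them, enlarge $\dom(f_c)$ to $N_i\cap\lambda$, where $\langle N_i\mid i<c\rangle$ is an increasing chain of $c$-models including $N^p_c$. Let $N$ be the union of the chain, and let $y$ be a lower bound with $\dom(f^y_c)=N\cap\lambda$. As $c$ is regular, every pattern for $y$ has been treated.
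\end{proof}

By Lemma \ref{completion} there is $(p',u')\leq(p,u)$ which agrees with $(p,u)$ below $c$, has $N^{p'}_c=N$ and $f^{p'}_c=f^y_c$, and whose other components extend those of $y$. Call $\nu\in A^{p'}_c$ \emph{good} if there is a head $(s_\nu,u_\nu)\leq(\nu(p\res c),u\res c)$ with $((s_\nu,u_\nu),y\oplus\nu)\in\mathcal O$.

Suppose that almost all $\nu$ are good. Since $|\bb U_{<c}|<c$, we may assume that $u_\nu$ has a constant value. Let $u''$ be $u'$ with this value in place of $u'\res c$. Let $\bar q:=\iota(\nu\mapsto s_\nu)(m_N)$. By \L o\'s's theorem, $\bar q\in\bb P^\lambda_c$ and $\bar q\leq p\res c$. By ($\gamma$) and Lemma \ref{completion} there is $q\leq p'$ with $q\res c=\bar q$ such that, for all $\nu\in A^q_c$, the object $\nu\res N$ is good, $u_{\nu\res N}=u''\res c$ and $\nu(\bar q)=s_{\nu\res N}$. Then $(q\one\nu,u'')\in\mathcal O$ for all $\nu\in A^q_c$. So $(q,u'')$ has an extension in $\mathcal O$ of height $\hgt(\bar q)<c$. This contradicts the choice of $(p,u)$.

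Hence almost no $\nu$ is good. Obtain $r_c$ from $(p',u')$ by discarding the good objects and completing above $c$. By Claim \ref{fusion}, $r_c$ has no extension in $\mathcal O$ of height $c$.
\end{proof}

\section{The main forcing construction}\label{construction}

\begin{defi}[Main forcing]
For $\lambda\in S^+$, the poset $\bb R_\lambda$ has the same conditions as $\Rbar_\lambda$. We set $(p',u')\leq(p,u)$ iff $p'\leq p$ and $p'$ forces that $u'_e\leq^{\dot t^e}u_e$ for all $e\neq\omega$ in $\bar S\cap\lambda$. Put $\bb R:=\bb R_\Lambda$.
\end{defi}

The identity is a projection from $\Rbar_\lambda$ onto $\bb R_\lambda$. For $c\in S\cap\lambda$, the assignments $t^e$ with $e<c$ depend only on $G_c$. Hence a generic $H\subseteq\bb R_\lambda$ induces a generic $H_c\subseteq\bb R_c$, and $(H_d)_c=H_c$. By Proposition \ref{factor}, $\bb R$ collapses all target intervals.

\begin{prop}\label{small}
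Let $H\subseteq\bb R_\lambda$ be generic.
\begin{enumerate}
\item If $c\in S\cap\lambda$ and $\xi<\pi_c$, then every subset of $\xi$ in $V[H]$ lies in $V[H_c]$.
\item Every limit element $\kappa<\lambda$ of $\bar S$ is a strong limit cardinal in $V[H]$.
\item If $\lambda=\Lambda$, then $\theta$ is inaccessible in $V[H]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(h_0,y_0)\in\Rbar_\lambda$ have height $d\in S$, and let $\mathcal O_i$, for $i<\xi<\pi_d$, be amalgamable. Then there is $y\leq y_0$ such that, for each $i$, the set $\{h\mid(h,y)\in\mathcal O_i\}$ contains a maximal antichain of $\Rbar_d$. To see this, build the antichains one element at a time using Theorem \ref{prikry}, strengthening the tail at each step. This takes fewer than $\pi_d$ steps in all.

(1) We use induction on $\lambda$. Let $\dot X$ name a subset of $\xi$, and let $\mathcal O_i$ consist of the conditions deciding ``$i\in\dot X$''. By density, $H$ contains a condition $(h_0,y)$ as above, of some height $d\geq c$. If $h\in H_d$ has its stem below that of $h_0$, then $(h,y)\in H$ by ($\dagger$). So $X$ is the set of $i$ for which some such $(h,y)$ forces $i\in\dot X$. Thus $X\in V[H_d]$, and if $d>c$ the induction hypothesis gives $X\in V[H_c]$.

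(2) This follows from (1), since $|\bb R_c|=\bar c$ and $c$ is preserved. For the latter, note that $\Rbar_c$ is a projection of a poset which splits at $c$: if $\hat c$ is not limit this follows from Proposition \ref{factor}, and if $\hat c$ is limit it is not needed, as the successor elements of $S$ are cofinal in $\kappa$.

(3) In the same way $\theta$ is a strong limit. Given a name for a function from $\xi<\theta$ to $\theta$, let $\mathcal O_i$ consist of the conditions which bound its $i$-th value, and take $d>\xi$. By ($\dagger$), the condition $(h_0,y)$ forces a bound for the whole range.
\end{proof}

The rest of the proof takes place in outer models which are easier to analyse.

\begin{notation}
For $e\in\bar S$ and $b=e^*$, put
$$\bb W_e:=\bb A^b_e\times\bb U_e\times\bb E^b_e,\qquad
\bb L_e:=\begin{cases}
\text{the trivial poset}, & \text{if } e=\omega;\\
\Rbar_e\times\bb F^b_e, & \text{if } e\in S;\\
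\bb P^-_b\times\bb U_{<e}, & \text{if $e$ is limit.}
\end{cases}$$
\end{notation}

The poset $\bb W_e$ is $\pi_e$-directed closed. By Proposition \ref{factor}, $\bb L_e\times\bb W_e$ projects onto $\Rbar_b$, and $\bb L_e\times\bb W_e\times\bb F^{b^*}_b\times\bb W_b$ projects onto $\Rbar_{b^*}$. If $e$ is not limit, these are products of the kind considered in Lemma \ref{split}, apart from the $\pi_e$-cc factor $\Rbar_e$. We now analyse $\bb L_\kappa$ for limit $\kappa$.

Put $\lambda:=\kappa^*$. For $c\in S\cap\kappa$ let
$$\bb C_c:=\prod_{e\in\bar S\cap[c,\kappa)}(\bb F^\lambda_e\times\bb A^\lambda_e\times\bb E^\lambda_e\times\bb U_e).$$
This poset is $\pi_c$-directed closed. It projects onto the poset $\bb C'_c$ in which each $\bb A^\lambda_e\times\bb E^\lambda_e$ is replaced by $\bb M^\lambda_e$.

Let $\bb D$ consist of all sequences $\langle f_e,x_e,u_e\rangle$ defined on a final segment of $\bar S\cap\kappa$, where one sequence extends another if it does so in the sense of $\bb C'_c$ from some $c$ on. Each $\bb C_c$ projects onto $\bb D$. By Lemma \ref{completion}, so does $\bb L_\kappa$. For a generic $D\subseteq\bb D$, let $\bb Q:=\bb L_\kappa/D$.

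Given an $\bb L_\kappa$-generic $L$ inducing $D$, we may force with $\bb C_c/D$ to obtain a $\bb C_c$-generic $C$. By the product lemma, $L$ is then $\bb Q$-generic over $V[C]$.

\begin{lemma}\label{tail}
Let $\bb Z$ be $\kappa^+$-closed and let $c\in S\cap\kappa$.
\begin{enumerate}
\item $\bb D$ adds no $\kappa$-sequences of ordinals.
\item $\bb C_c\times\bb Z$ preserves $\kappa$ and $\kappa^+$, and forces that $\bb Q$ is $\kappa^+$-cc.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For every $d\in S\cap\kappa$, the poset $\bb D$ is a projection of the $\pi_d$-closed poset $\bb C_d$. So it adds no ${<}\kappa$-sequences. As $\kappa$ is singular, it adds no $\kappa$-sequences either.

(2) The product splits at every element of $S\cap\kappa$, so it preserves $\kappa$ and $\kappa^+$. Work in the extension, and let $C'\subseteq\bb C'_c$ be the induced generic. A condition of $\bb L_\kappa$ lies in $\bb Q$ iff its components belong to $C'$ from some point on. After a one-step extension we may assume that it has height $d\geq c$, and that all its components $f_e,x_e,u_e$ with $e\geq d$, except possibly $f_d$, belong to $C'$.

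Among $\kappa^+$ such conditions, $\kappa^+$ many have the same height $d$ and the same head. The poset $\bb F^\lambda_d\times\bb C_c\times\bb Z$ splits at $d^*$, with $\bb F^\lambda_d$ in the low part. So $\bb F^\lambda_d$ is $d^*$-cc in our model, and two of the conditions have compatible $f_d$. Their remaining components have a common extension $w\in C'$. By Lemma \ref{completion}, densely many $w'\leq w$ agree above $d$ with a common extension of the two conditions in $\bb L_\kappa$. Some such $w'$ is in $C'$, so the two conditions are compatible in $\bb Q$.
\end{proof}

For the rest of the paper we fix a generic $H\subseteq\bb R$.

\section{$\square^*_\mu$ fails at the target intervals}\label{regular}

The next lemma is Mitchell's argument, in a form that allows the poset adding $t$ to be much longer than the collapse.

\begin{lemma}\label{mitchell}
Let $\tau\leq\pi<\rho$, with $\tau$ and $\pi$ regular and uncountable and $\rho$ inaccessible. Let $V\subseteq V_1\subseteq V_2$ be generic extensions such that:
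\begin{enumerate}
\item $V_1$ has no new ${<}\tau$-sequences of ordinals, and $V_2$ is a $\tau$-cc extension of $V_1$;
\item $t=\langle t_\xi\mid\xi<\rho\rangle\in V_2$ consists of distinct subsets of some cardinal $\zeta<\tau$;
\item in $V_2$, $\rho$ is regular, $\bb U(\pi,\rho)^V$ is $\rho$-cc, and there are stationarily many $\gamma<\rho$ which $\bb U(\pi,\gamma)^V$ forces to be regular.
\end{enumerate}
Let $M$ be generic over $V_2$ for $(\bb U(\pi,\rho)^V,\leq^t)$. Then $V_2[M]$ contains no tree of height $\rho$, with levels of size ${\leq}\pi$, which has a map into $\pi$ that is injective on chains.
\end{lemma}
\begin{proof}
Suppose that $T$ is such a tree and $f$ is such a map. We may assume that the $\alpha$-th level is included in $\{\alpha\}\times\pi$. By the $\rho$-cc there is a club in $V_2$ of ordinals $\gamma$ for which $T\res\gamma$ and $f\res(T\res\gamma)$ lie in $V_2[M\res\gamma]$. By (3), choose such a $\gamma>\pi$ which is regular in $V_2[M\res\gamma]$. In that model $T\res\gamma$ is a $\gamma$-tree, and $f$ shows that it has no cofinal branch. But it has one in $V_2[M]$, given by any node on level $\gamma$. We show that this is impossible.

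Put $Y:=V_1[t\res\gamma][M\res\gamma]$. The filter $M\res\gamma$ is the projection of a generic for $\bb U(\pi,\gamma)^V$, and this poset is $\tau$-closed in $V_1$. By Easton's lemma, $Y$ has the same ${<}\tau$-sequences of ordinals as $V_1[t\res\gamma]$, and $V_2[M\res\gamma]$ is a $\tau$-cc extension of $Y$. Also, $Y\models 2^\zeta\geq\gamma$.

Let $\bb U'$ be the set of $z\in\bb U(\pi,\rho)^V$ with $\dom(z)\cap\gamma=\emptyset$. Order it by setting $z'\leq' z$ iff $z'\leq^{t'}z$ for all assignments $t'$ extending $t\res\gamma$. Then $\bb U'\in Y$. By the argument of Section \ref{overview}, $\bb U'$ projects onto the poset which takes $V_2[M\res\gamma]$ to $V_2[M]$. By Fact \ref{unger}, it only remains to show that $\bb U'$ is $\tau$-closed in $Y$.

Let $\langle z_n\mid n<\chi\rangle\in Y$ be decreasing, with $\chi<\tau$. This sequence lies in $V_1[t\res\gamma]$. That model is the extension of $V_1$ by the complete subalgebra generated by the Boolean values of ``$i\in\dot t_\xi$'' for $\xi<\gamma$. By the $\tau$-cc, every element of this subalgebra is the value of a formula below $\gamma$ of size ${<}\tau$. So there is in $V_1$ a set $\Phi$ of fewer than $\tau$ triples $(\varphi,n,z)$, with $\varphi$ such a formula, such that $z_n$ is the unique $z$ for which $(\varphi,n,z)\in\Phi$ for some $\varphi$ true under $t$. By (1), $\Phi\in V$.

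For each $\alpha$ in the domain of some $z$ occurring in $\Phi$, glue the pairs $(\varphi,z(\alpha))$ into an $\alpha$-term $z^*(\alpha)$. This is legitimate since $\alpha\geq\gamma$. Under any assignment extending $t\res\gamma$, the value of $z^*(\alpha)$ is the union of the values of the $z_n(\alpha)$. Hence $z^*$ is a lower bound.
\end{proof}

\begin{theo}\label{tops}
Let $(\pi,\rho)$ be a target interval of $e\in\bar S$. In $V[H]$, $\rho$ is a successor cardinal which carries no special Aronszajn tree.
\end{theo}
\begin{proof}
Put $b:=e^*$. Since $\rho\leq\pi_b<\pi_{b^*}$, Proposition \ref{small} allows us to work in $V[H_{b^*}]$. Write
$$\bb W_e\times\bb F^{b^*}_b\times\bb W_b=\bb Z\times\bb U(\pi,\rho).$$
In a further extension, choose a generic $L\times Z\times U$ for $\bb L_e\times\bb Z\times\bb U(\pi,\rho)$ which projects to $H_{b^*}$. Let $t\in V[L\times Z]$ be the assignment attached to $(\pi,\rho)$. This is $t^e$ if $\rho=\eta_e$, and an initial segment of the $\bb A^b_e$-generic sequence otherwise. Let $M$ be the projection of $U$ determined by $t$. Then $V[H_{b^*}]\subseteq V[L\times Z][M]$.

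If $e$ is not limit, put $\bb B:=\bb L_e\times\bb Z$ and $V_3:=V[L\times Z]$. If $e=\kappa$ is limit, fix $c\in S\cap\kappa$ and let $C$ be $\bb C_c/D$-generic over $V[L\times Z\times U]$. Then put $\bb B:=\bb C_c\times\bb Z$ and $V_3:=V[C\times Z][L]$. In both cases $M$ is generic over $V_3$.

\begin{claim}
Clause (3) of Lemma \ref{mitchell} holds in $V_3$, and hence in every model between $V$ and $V_3$.
\end{claim}
\begin{proof}[Proof of claim]
Let $\Gamma\in V$ be the set of Mahlo cardinals in $(\pi,\rho)$. If $e=\kappa$, keep only those which are limit points of $K^b_{e'}$ for all $e'<\kappa$. In that case $\rho\in K^b_\kappa$, so $\rho$ is itself such a limit point. In all cases $\Gamma$ is stationary in $\rho$.

No $\gamma\in\Gamma\cup\{\rho\}$ lies in an interval occurring in $\bb B$. Hence $\bb B\times\bb U(\pi,\gamma)$ splits at $\gamma$, with $\bb U(\pi,\gamma)$ in the low part. It follows that in $V^{\bb B}$ the cardinal $\rho$ is regular, $\Gamma$ is stationary, $\bb U(\pi,\rho)$ is $\rho$-cc, and $\bb U(\pi,\gamma)$ preserves the regularity of each $\gamma\in\Gamma$.

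If $e=\kappa$, we still have to force with $\bb Q$. By Lemma \ref{tail}, $\bb Q$ is $\kappa^+$-cc in the extension by $\bb B\times\bb U(\pi,\gamma)$ for each $\gamma\in\Gamma\cup\{\rho\}$. As $\kappa^+\leq\pi$, these properties persist to $V_3$.
\end{proof}

In particular $\rho$ remains regular, and so it is a successor cardinal in $V[H]$. It remains to choose $\tau$, $V_1$ and $V_2\supseteq V[L\times Z]$ satisfying clauses (1) and (2) of Lemma \ref{mitchell}.

$\blacktriangleright$ Suppose that $(\pi,\rho)\in\mathcal I^b_e$. Put $\tau:=\eta_e$ and $\zeta:=\pi_e$. The poset $\bb B$ splits at $\eta_e$. For $e=\omega$ its low part is just $\bb A^b_\omega$, and for limit $e$ we use that $\eta_e\in K^b_e$. Let $V_1$ be the extension by the high part, and let $V_2:=V_3$. In the limit case, Lemma \ref{tail} shows that $V_2$ is still a $\tau$-cc extension of $V_1$.

$\blacktriangleright$ Suppose that $\rho=\eta_e$ and $e\in S$. Put $\tau:=\pi_e$ and $\zeta:=\pi_{\hat e}$. Let $V_1$ be the extension by the $\pi_e$-closed poset $\bb F^b_e\times\bb Z$. Let $V_2:=V_3$, which is an extension of $V_1$ by the $\pi_e$-cc poset $\Rbar_e$.

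$\blacktriangleright$ Suppose that $\rho=\eta_e$ and $e=\kappa$ is limit. Put $\tau:=\kappa^+$, $\zeta:=\kappa$, $V_1:=V[D][Z]$ and $V_2:=V[L\times Z]$. By Lemma \ref{tail}(1), $V_1$ has no new $\kappa$-sequences of ordinals. The poset $\bb Q$ is $\kappa^+$-cc in $V_1$, because it is so in $V[C\times Z]$.

A special Aronszajn tree on $\rho$ in $V[H]$ would lie in $V_2[M]$, which contradicts Lemma \ref{mitchell}.
\end{proof}

\section{$\square^*_\mu$ fails at singular cardinals}\label{singular}

\begin{defi}
Let $\pi<\sigma$, with $\pi$ regular and uncountable. A \emph{$\pi$-thin sequence} for $\sigma$ is a sequence $\langle\mathcal D_\beta\mid\beta<\sigma^+\rangle$ with $\mathcal D_\beta\subseteq[\beta]^{<\pi}$ and $|\mathcal D_\beta|\leq\sigma$, such that every $\gamma<\sigma^+$ of cofinality $\pi$ has a club $d$ of order type $\pi$ with $d\cap\beta\in\mathcal D_\beta$ for all limit points $\beta<\gamma$ of $d$.
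\end{defi}

The next lemma uses the splitting argument of Magidor and Shelah \cite{MS}. It is close in spirit to the refutation of weak square from Rado's conjecture by Todor\v cevi\'c and Torres P\'erez \cite{TT}.

\begin{lemma}\label{nothin}
Let $\sigma$ be a singular strong limit cardinal, and let $\cof(\sigma)<\pi<\rho<\sigma$ with $\pi$ regular and $\rho\in K$. Let $\bb Y=\bb U(\pi,\rho)\times\bb Y_0\times\bb Y_1$. Here $\bb Y_1$ is $\rho$-directed closed, and $\bb Y_0$ is a product of fewer than $\pi$ Easton products whose intervals $(\pi',\rho')$ satisfy $\pi\leq\pi'<\rho'<\rho$. Assume that $\sigma$ and $\sigma^+$ are preserved in $W:=V^{\bb Y}$. Then $W$ contains no $\pi$-thin sequence for $\sigma$.
\end{lemma}
\begin{proof}
Put $\delta:=\sigma^+$ and $\chi:=\cof(\sigma)$. As $\bb Y$ is $\pi$-closed, $\sigma^{<\chi}=\sigma$ and $2^{<\pi}<\sigma$ in $W$. Suppose that $\langle\mathcal D_\beta\rangle\in W$ is $\pi$-thin. We may close each $\mathcal D_\beta$ under subsets.

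In $V^{\bb Y_1}$ let $j$ be a $\delta$-supercompactness embedding with critical point $\rho$. Then
$$j(\bb U(\pi,\rho)\times\bb Y_0)\cong\bb U(\pi,\rho)\times\bb Y_0\times\bb K,$$
where $\bb K$ is $\pi$-closed and collapses $\delta$ to $\pi$. So $j$ lifts in $W^{\bb K}$ to $j\colon W\to W'$, and $\sup j[\delta]<j(\delta)$ has cofinality $\pi$ in $W'$. Let $d'$ be a club in $\sup j[\delta]$ as provided by $j(\langle\mathcal D_\beta\rangle)$, and put $d:=j^{-1}[d']$. Since $j$ is continuous at ordinals of cofinality ${<}\pi$, the set $d$ is a club in $\delta$ of order type $\pi$.

If $\beta<\delta$ is a limit point of $d$, then $d\cap\beta\in W$ and
$$j(d\cap\beta)=j[d\cap\beta]\subseteq d'\cap j(\beta)\in j(\mathcal D_\beta).$$
By elementarity, $d\cap\beta\in\mathcal D_\beta$. Let $\dot d$ be a $\bb K$-name forced to have these properties, and work in $W$.

For each $r\in\bb K$ there is $\xi<\pi$ such that the $\xi$-th element of $\dot d$ has unboundedly many possible values below $r$, since otherwise $r$ would force $\dot d$ to be bounded in $\delta$. We can therefore build a tree of conditions $\langle r_s\mid s\in{}^{<\chi}\sigma\rangle$, decreasing along branches, and an increasing continuous sequence $\langle\beta_i\mid i\leq\chi\rangle$ below $\delta$, with the following property. For each $s$ of length $i$ there is $\xi_s$ such that the conditions $r_{s\one n}$, for $n<\sigma$, force pairwise distinct values in $(\beta_i,\beta_{i+1})$ for the $\xi_s$-th element of $\dot d$.

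For each $x\in{}^\chi\sigma$, take a lower bound of $\langle r_{x\res i}\mid i<\chi\rangle$ which decides $\dot d\cap\beta_\chi$. It forces that $\beta_\chi$ is a limit point of $\dot d$, so the decided set lies in $\mathcal D_{\beta_\chi}$. Distinct $x$ give distinct sets. Hence $|\mathcal D_{\beta_\chi}|\geq\sigma^\chi>\sigma$, a contradiction.
\end{proof}

\begin{lemma}\label{transfer}
Let $\sigma$ be singular in $W$, and let $V_2$ be a $\sigma^+$-cc extension of $W$. Suppose that $\langle\mathcal C_\beta\rangle\in V_2$ is a $\square^*_\sigma$-sequence such that:
\begin{enumerate}
\item if $\cof^W(\gamma)=\pi$, then each member of $\mathcal C_\gamma$ includes a club from $W$;
\item each member of each $\mathcal C_\beta$ includes at most $\sigma$ sets from $([\beta]^{<\pi})^W$.
\end{enumerate}
Then $W$ contains a $\pi$-thin sequence for $\sigma$.
\end{lemma}
\begin{proof}
By (2) and the chain condition, there is $\langle\mathcal D_\beta\rangle\in W$ with $|\mathcal D_\beta|\leq\sigma$ such that $\mathcal D_\beta$ contains every $x\in([\beta]^{<\pi})^W$ that is included in a member of $\mathcal C_\beta$. Given $\gamma$ of $W$-cofinality $\pi$, take $C\in\mathcal C_\gamma$ and a club $d\subseteq C$ in $W$ of order type $\pi$. For each limit point $\beta<\gamma$ of $d$ we have $d\cap\beta\subseteq C\cap\beta\in\mathcal C_\beta$, so $d\cap\beta\in\mathcal D_\beta$.
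\end{proof}

\begin{theo}\label{gaps}
Let $e\in\bar S$ and let $\sigma\in F^{e^*}_e$ be singular. Then $\sigma$ and $\sigma^+$ are cardinals in $V[H]$, and $\square^*_\sigma$ fails there.
\end{theo}
\begin{proof}
Put $b:=e^*$, so that $\sigma<b$. By Proposition \ref{small} we may work in $V[H_b]$. If $e$ is not limit, put $\bb B:=\bb L_e\times\bb W_e$, and let $V_2\supseteq V[H_b]$ be a $\bb B$-generic extension. If $e$ is limit, put $\bb B:=\bb C_c\times\bb W_e$ for some $c\in S\cap e$, and let $V_2\supseteq V[H_b]$ be an extension by $\bb B$ followed by $\bb Q$.

The poset $\bb B$ splits at each element of $K^b_e\cap(\eta_e,\sigma)$, and these are cofinal in $\sigma$. So, using Lemma \ref{tail} in the limit case, $\sigma$ and $\sigma^+$ are cardinals in $V_2$.

Choose such an element $\pi>\cof(\sigma)$, and let $\rho$ be the next one. Then $(\pi,\rho)\in\mathcal I^b_e$, and $\rho\in K$ because $\rho<b$. The high part $\bb Y$ of $\bb B$ at $\pi$ has the form required by Lemma \ref{nothin}. Here $\bb Y_0$ is trivial unless $e$ is limit, in which case it consists of the parts between $\pi$ and $\rho$ of the $\bb E^b_{e'}$ for $c\leq e'<e$.

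Now $V_2$ is a $\pi$-cc extension of $W:=V^{\bb Y}$. Suppose that $V[H_b]$ has a $\square^*_\sigma$-sequence, with order types ${<}\sigma$. Clause (1) of Lemma \ref{transfer} holds by the $\pi$-cc. For clause (2), each club in the sequence is covered by a set in $W$ of size ${<}\sigma$. Such a set has fewer than $\sigma$ subsets of size ${<}\pi$ in $W$, since $\bb Y$ is $\pi$-closed and $\sigma$ is a strong limit in $V$. So Lemmas \ref{transfer} and \ref{nothin} contradict each other.
\end{proof}

\begin{theo}\label{limits}
Let $\kappa\in\bar S$ be limit. Then $\kappa$ and $\kappa^+$ are cardinals in $V[H]$, and $\square^*_\kappa$ fails there.
\end{theo}
\begin{proof}
Put $\lambda:=\kappa^*$. As before we may work in $V[H_\lambda]$. Fix $e\in S\cap\kappa$ above $\cof^V(\kappa)$, and put $c:=e^*$. Choose consecutive elements $\pi<\rho$ of $K^c_e\cap(\eta_e,c)$. Then $(\pi,\rho)\in\mathcal I^c_e$ and $\rho\in K$.

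Let $L\times Z$ be a generic for $\bb L_\kappa\times\bb W_\kappa$ which projects to $H_\lambda$, and let $C$ be $\bb C_c/D$-generic over $V[L\times Z]$. Put $V':=V[C\times Z]$. By Lemma \ref{tail}, $\kappa$ and $\kappa^+$ are cardinals in $V'$, and $V'[L]$ is a $\kappa^+$-cc extension of $V'$. With Proposition \ref{small}(2), this gives the first assertion.

The filter $L$ induces a generic for $\Rbar_c$, which is a projection of $\bb B:=\bb L_e\times\bb W_e$. Force over $V'[L]$ with the quotient to obtain a $\bb B$-generic $B$, and put $V_2:=V'[L][B]$. Since $|\bb B|<\kappa$, this is still a $\kappa^+$-cc extension of $V'$. Moreover, $B$ is generic over $V'$, because $\bb B$ is $\pi_c$-cc and $V'$ is a $\pi_c$-closed extension of $V$.

Split $\bb B$ at $\pi$, and let $W$ be the extension of $V'$ by the high part of $B$. Then:
\begin{itemize}
\item $W$ is an extension of $V$ by $\bb U(\pi,\rho)\times\bb Y_1$, where $\bb Y_1$ is $\rho$-directed closed;
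\item $V_2$ is a $\kappa^+$-cc extension of $W$, and it includes $V[H_\lambda]$;
\item $V'[B]$ is a $\pi$-cc extension of $W$, and it includes $V[H_c]$.
\end{itemize}
Suppose that $\langle\mathcal C_\beta\rangle\in V[H_\lambda]$ is a $\square^*_\kappa$-sequence with order types ${<}\kappa$. By Lemma \ref{nothin}, it suffices to verify the hypotheses of Lemma \ref{transfer}.

For (1), let $\cof^W(\gamma)=\pi$ and $C_\gamma\in\mathcal C_\gamma$. Then $\xi:=\cof^V(\gamma)<\rho$. Fix a club $d\subseteq\gamma$ in $V$ of order type $\xi$. By Proposition \ref{small}(1), all subsets of $d$ in $V[H_\lambda]$ lie in $V[H_c]\subseteq V'[B]$, where $\gamma$ has cofinality $\pi$. So $\gamma$ has uncountable cofinality in $V[H_\lambda]$, and $C_\gamma\cap d$ is a club which lies in $V'[B]$. By the $\pi$-cc, it includes a club from $W$.

For (2), every set of ordinals in $W$ of size ${<}\pi$ lies in $V$, and hence in $V[H_\lambda]$. There $\kappa$ is a strong limit cardinal, so a club of order type ${<}\kappa$ has fewer than $\kappa$ subsets.
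\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{small}, $\theta$ is inaccessible in $V[H]$. Let $\mu<\theta$ be an uncountable cardinal of $V[H]$, and let $\rho$ be its successor there. Then $\rho$ is a $V$-cardinal above $\omega_1^V$ which lies in no target interval. By the definition of these intervals, one of the following holds.
\begin{enumerate}
\item[(a)] $\rho$ is the upper endpoint of a target interval.
\item[(b)] $\rho$ is a limit of such endpoints.
\item[(c)] $\rho=(\sigma^+)^V$, where $\sigma$ is either a singular element of some $F^{e^*}_e$ or a limit element of $\bar S$.
\end{enumerate}
By Theorem \ref{tops} the upper endpoints are cardinals in $V[H]$, so (b) is impossible. In case (a), $\square^*_\mu$ fails by Theorem \ref{tops}. In case (c) we have $\mu=\sigma$, and $\square^*_\mu$ fails by Theorem \ref{gaps} or Theorem \ref{limits}. This proves (1). Clause (2) follows from (1) and Specker's theorem.
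\end{proof}

\end{document}
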